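\documentclass[12pt,reqno]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{cite,enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\des}{des}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Zeros of Eulerian combinations: barycentric subdivisions of
polytopes and even permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chain polynomial of a convex $d$-polytope $P$ is
\begin{align*}
 f(P;z)=\sum_{j=0}^d c_j(P)z^j,
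\end{align*}
where $c_j(P)$ counts the chains of $j$ nonempty proper faces of $P$.
It is the $f$-polynomial of the barycentric subdivision of the boundary
of $P$. Brenti and Welker asked in 2008 whether its zeros are always
real. We show that the answer is negative in every dimension $d\geq38$.
For $d\geq88$, the $f$-vector and the $h$-vector of the subdivision need
not even be log-concave. The examples are analysed with the transformed
Eulerian polynomials of Tang and Liu. With the same polynomials we prove
the conjecture of Fulman, Kim, Lee and Petersen that the descent
polynomials of even and of odd permutations have only real zeros, and we
prove the corresponding statement for signed permutations.
\end{abstract}

\section{Introduction}
\hspace*{\parindent}
Let $P$ be a convex polytope of dimension $d$. The \emph{barycentric
subdivision} of its boundary is the simplicial complex whose faces are the
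chains $F_1\subsetneq\cdots\subsetneq F_j$ of nonempty proper faces of
$P$. Write $c_j(P)$ for the number of such chains with $j$ members, so
that $c_0(P)=1$. The $f$-polynomial and the $h$-polynomial of this
complex are
\begin{equation}\label{E1.1}
 f(P;z)=\sum_{j=0}^d c_j(P)z^j,\qquad
 h(P;x)=(1-x)^df\Big(P;\frac{x}{1-x}\Big).
\end{equation}
We call $f(P;z)$ the \emph{chain polynomial} of $P$. We write $p\in\RZ$
if $p$ is a real polynomial all of whose zeros are real. By \eqref{E1.1},
$f(P;z)\in\RZ$ if and only if $h(P;x)\in\RZ$.

Brenti and Welker~\cite{BW2008} proved that $h(P;x)\in\RZ$ when $P$ is
simplicial or simple, and asked whether this holds for all convex
polytopes. It holds for $d\leq5$ by a theorem of Gal~\cite{G2005} on flag
spheres, and for cubical polytopes by a theorem of
Athanasiadis~\cite{A2021}. Athanasiadis and
Kalampogia-Evangelinou~\cite{AK2023} showed that the property passes to
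pyramids and prisms. To our knowledge the general question has remained
open. Our main result answers it in the negative.

\begin{theorem}\label{T1.1}
For every $d\geq38$ there is a convex $d$-polytope $P$ such that $f(P;z)$
and $h(P;x)$ have nonreal zeros. Moreover, $P$ can be obtained by gluing,
along a simplex facet, two polytopes whose chain polynomials belong to
$\RZ$.
\end{theorem}

A polynomial in $\RZ$ with nonnegative coefficients has log-concave
coefficients. This weaker property fails as well.

\begin{theorem}\label{T1.2}
\begin{enumerate}[(i)]
\item For every $d\geq88$ there is a convex $d$-polytope $P$ such that
$c_2(P)^2<c_1(P)c_3(P)$ and the coefficients of $h(P;x)$ are not
log-concave.
\item Let $j\geq2$. For all sufficiently large $d$ there is a convex
$d$-polytope $P$ such that $c_j(P)^2<c_{j-1}(P)c_{j+1}(P)$.
\end{enumerate}
\end{theorem}

For simplices and cubes, $h(P;x)$ is an Eulerian polynomial of type $A$
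or $B$. Our last result splits these polynomials according to sign. Let
$A_n^+(x)$ and $A_n^-(x)$ be the sums of $x^{\des(\pi)}$ over the even and
the odd permutations of $[n]=\{1,\ldots,n\}$. Let $B_n^+(x)$ and
$B_n^-(x)$ be the sums over the signed permutations of determinant $1$ and
$-1$, where a descent is an index $0\leq i<n$ with $\pi_i>\pi_{i+1}$ and
$\pi_0=0$. Fulman, Kim, Lee and Petersen~\cite{FKLP2021} proved central
limit theorems for their coefficients. The next theorem settles the
real-rootedness conjecture made there. For related results on
derangements and on other combinations of Eulerian polynomials, see
\cite{Al2026,M2026}.

\begin{theorem}\label{T1.3}
For $n\geq2$, the polynomials $A_n^\pm(x)$ and $B_n^\pm(x)$ belong to
$\RZ$.
\end{theorem}

We use some tools from the work of Tang and Liu~\cite{TL2026} on
$w$-polynomials of graphs. They turn the Eulerian polynomials into the
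iterates $R_n(t)$ of one differential operator $\LL$, reduce the case of a
cycle to $R_n(t)\pm1$, and compare the two terms. They treat gluing along
a complete subgraph through an identity for the counting polynomials.
For polytopes glued along a simplex the analogous identity
is additive. It leads to sums $\mu a+\nu b$, where $a$ and $b$ are
real-rooted polynomials generated by $\LL$ and the weights $\mu,\nu>0$ are
arbitrary. For suitable weights, $b$ dominates the coefficient of $z$ and
$a$ dominates that of $z^3$, and this forces nonreal zeros. The derivative
inequality of \cite{TL2026} is needed only for Theorem~\ref{T1.3}, where
the oscillation of one term dominates throughout.

The geometric tools are known. The polytopes behind $a$ are a variant of
the projected products of polygons of Ziegler~\cite{Z2004} and of Sanyal
and Ziegler~\cite{SZ2010}, which extend the neighborly cubical polytopes
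of Joswig and Ziegler~\cite{JZ2000}. Adding face numbers by gluing is the
classical way to produce non-unimodal $f$-vectors, see
\cite[Section~8.6]{Z1995}.

Section~\ref{S2} collects the facts on $R_n(t)$ and on chains that we
need. Section~\ref{S3} deals with gluing and with the polynomial $b$, and
Section~\ref{S4} constructs the polytopes that give $a$.
Theorems~\ref{T1.1} and~\ref{T1.2} are proved in Section~\ref{S5}, and
Theorem~\ref{T1.3} in Section~\ref{S6}.

\section{Eulerian polynomials and chain polynomials}\label{S2}
\hspace*{\parindent}
This section relates the chain polynomial to the polynomials $R_n(t)$ and
gives a necessary condition for real zeros. Throughout the paper, the
variables $x$, $z$ and $t$ are linked by
\begin{equation*}
 z=\frac{x}{1-x},\qquad t=1+2z=\frac{1+x}{1-x}.
\end{equation*}
As in \cite{TL2026}, let
\begin{equation*}
 \LL p(t)=\frac12\frac{d}{dt}\bigl((t^2-1)p(t)\bigr),\qquad
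 R_1=1,\qquad R_{n+1}=\LL R_n.
\end{equation*}
Let $A_n(x)$ be the descent polynomial of all permutations of $[n]$. By
\cite[Lemma~2.1]{TL2026} and the classical formula
$\sum_qq^nx^q=xA_n(x)/(1-x)^{n+1}$, we have
\begin{equation}\label{E2.1}
 A_n(x)=(1-x)^{n-1}R_n(t),\qquad
 \sum_{q\geq1}q^nx^q=z(1+z)R_n(t),\qquad n\geq1.
\end{equation}
By Rolle's theorem, $\LL$ maps $\RZ$ into $\RZ$. We also need a shifted
form of this fact.

\begin{lemma}\label{L2.1}
Let $-1<\kappa<1$. If $p(t)$ has degree $e\geq0$ and $e$ distinct zeros in
$(-1,1)$, then $(\LL+\kappa)p(t)$ has degree $e+1$ and $e+1$ distinct
zeros in $(-1,1)$.
\end{lemma}
\begin{proof}
The operator raises the degree by one, since it multiplies the leading
coefficient by $1+e/2$. With $\omega(t)=(1-t)^{1+\kappa}(1+t)^{1-\kappa}$,
we have
\begin{equation*}
 (\LL+\kappa)p=(t+\kappa)p+\frac{t^2-1}{2}p'
 =\frac{t^2-1}{2\omega}(\omega p)',\qquad -1<t<1.
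\end{equation*}
The function $\omega p$ is continuous on $[-1,1]$ and has $e+2$ distinct
zeros there. Rolle's theorem gives the claim.
\end{proof}

Two counting functions will be attached to a polytope $P$. For $q\geq1$,
let $y(P;q)$ count the multichains $F_1\subseteq\cdots\subseteq F_q$ of
nonempty proper faces, and let $Z(P;q)$ count the multichains
$\emptyset=F_0\subseteq\cdots\subseteq F_q=P$ of arbitrary faces. Sorting
multichains by their sets of distinct members gives
\begin{equation}\label{E2.2}
 y(P;q)=\sum_{j\geq1}c_j(P)\binom{q-1}{j-1},\qquad
 Z(P;q)=\sum_{j\geq0}c_j(P)\binom{q}{j+1}.
\end{equation}
Equivalently,
\begin{equation}\label{E2.3}
 1+\sum_{q\geq1}y(P;q)x^q=f(P;z),\qquad
 \sum_{q\geq1}Z(P;q)x^q=z(1+z)f(P;z).
\end{equation}

Nonreal zeros will be detected by the following standard consequence of
the Cauchy--Schwarz inequality.

\begin{lemma}\label{L2.2}
Let $g(z)=\sum_{j\geq1}g_jz^j$ be a polynomial with nonnegative
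coefficients and $g_1,g_3>0$. If $g\in\RZ$, then
\begin{equation}\label{E2.4}
 \frac{g_2^2}{g_1g_3}+\frac{3g_2g_4}{g_3^2}\geq4.
\end{equation}
\end{lemma}
\begin{proof}
Write $g(z)=g_1z\prod_i(1+\theta_iz)$ with $\theta_i>0$. The elementary
symmetric functions of the $\theta_i$ are $e_k=g_{k+1}/g_1$. By Newton's
identities, the inequality
$(\sum\theta_i^2)^2\leq(\sum\theta_i)(\sum\theta_i^3)$ reads
\begin{equation*}
 (e_1^2-2e_2)^2\leq e_1(e_1^3-3e_1e_2+3e_3).
\end{equation*}
This simplifies to $4e_2^2\leq e_1^2e_2+3e_1e_3$. Division by $e_2^2$
gives \eqref{E2.4}.
\end{proof}

\section{Connected sums and pyramids}\label{S3}
\hspace*{\parindent}
Here we compute the effect of gluing on the chain polynomial and describe
the first of our two families of polytopes. From now on $d\geq4$.

Suppose that $P$ and $P'$ are $d$-polytopes with simplex facets $F$ and
$F'$. Then there is a convex $d$-polytope $P\#P'$, their \emph{connected
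sum}, whose boundary complex arises from those of $P$ and $P'$ by
identifying $F$ with $F'$ and deleting this common facet. It is the union
of $P$ and a sufficiently flat projective image of $P'$, see
\cite[Section~3.2]{RG1996}.

\begin{lemma}\label{L3.1}
With this notation,
\begin{equation}\label{E3.1}
 f(P\#P';z)=f(P;z)+f(P';z)-(1+2z)f(F;z).
\end{equation}
The last term depends only on $d$.
\end{lemma}
\begin{proof}
A chain of $P\#P'$ consists of faces of its largest member. So it is a
chain of $P$ or of $P'$ that avoids the common facet. In each of $P$ and
$P'$, the chains through that facet contribute $zf(F;z)$. The chains of
proper faces of $F$ belong to both polytopes and contribute $f(F;z)$.
\end{proof}

A polytope with a small facet can be given a simplex facet at a small
cost.

\begin{lemma}\label{L3.2}
Let $P$ be a $d$-polytope with a facet that has at most $3^{d-1}$ nonempty
faces. Then there is a $d$-polytope $\widehat P$ with a simplex facet such
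that $|c_j(\widehat P)-c_j(P)|\leq C_d$ for all $j$, where $C_d$ depends
only on $d$.
\end{lemma}
\begin{proof}
To \emph{stack} on a facet $F$ means to add a vertex that lies beyond $F$
and beneath all other facets. This replaces $F$ by the pyramids over its
proper faces. The resulting change in the chain polynomial depends only on
the combinatorial type of $F$.

Suppose that $F$ is a $k$-fold pyramid over a polytope $B$ of dimension
$d-1-k\geq2$. After stacking on $F$, one of the new facets is a
$(k+1)$-fold pyramid over a facet of $B$. We start with the given facet
and $k=0$, and stack $d-2$ times in this way. The last facet obtained is a
$(d-2)$-fold pyramid over a segment, which is a simplex. For fixed $d$,
the facets used belong to finitely many combinatorial types, and the bound
follows.
\end{proof}

For $N\geq3$, let $T_N$ be the $(d-2)$-fold pyramid over an $N$-gon. It is
a $d$-polytope, and the $(d-2)$-fold pyramid over an edge of the $N$-gon
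is a simplex facet. Put
\begin{equation}\label{E3.2}
 \beta(q)=q^{d-1}(q^2-1),\qquad
 b(z)=\sum_jb_jz^j=R_{d+1}(t)-R_{d-1}(t).
\end{equation}

\begin{proposition}\label{P3.3}
\begin{enumerate}[(i)]
\item We have $f(T_N;z)=R_{d-1}(t)+\frac N3b(z)$, and this polynomial
belongs to $\RZ$.
\item The $b_j$ are nonnegative, $b_0=0$, $b_1=\beta(2)$, and
\begin{equation}\label{E3.3}
 \beta(j+1)-(j+1)\beta(j)\leq b_j\leq\beta(j+1),\qquad j\geq1.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
An $N$-gon has $c_1=c_2=2N$, so its function $Z$ equals $q+N(q^3-q)/3$ by
\eqref{E2.2}. Taking a pyramid multiplies the face lattice by a
two-element chain, and therefore multiplies $Z$ by $q$. Hence
$Z(T_N;q)=q^{d-1}+N\beta(q)/3$. The formula in (i) follows from
\eqref{E2.1} and \eqref{E2.3}. Since $R_3-R_1=\frac32(t^2-1)$, it can be
written as
\begin{equation*}
 f(T_N;z)=\LL^{d-2}\Big(1+\frac N2(t^2-1)\Big).
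\end{equation*}
The quadratic has real zeros, so $f(T_N;z)\in\RZ$.

Letting $N\to\infty$ in (i) shows that $b_j\geq0$. By \eqref{E2.2},
$\beta(q)=\sum_ib_i\binom{q}{i+1}$. The values $q=1$ and $q=2$ give $b_0$
and $b_1$. For $q=j+1$ we obtain
\begin{equation*}
 0\leq\beta(j+1)-b_j=\sum_{i<j}b_i\binom{j+1}{i+1}
 \leq(j+1)\sum_{i<j}b_i\binom{j}{i+1}=(j+1)\beta(j).\qedhere
\end{equation*}
\end{proof}

\section{Projected products of polygons}\label{S4}
\hspace*{\parindent}
The second family consists of polytopes with very many long chains. We use
the projection method of \cite{Z2004,SZ2010}. Since we need all the chain
numbers, we give the construction in full. Write
\begin{equation}\label{E4.1}
 d=2r+\eps+1,\qquad \eps\in\{1,2\},\qquad
 \alpha(q)=q^\eps(8q^2-3)^r.
\end{equation}

Let $\ell\geq4$ be even. Place $\eps$ segments and $r$ regular
$\ell$-gons, all centred at the origin, in complementary coordinate
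subspaces of $\RR^{d-1}$. Their convex hull $K$ is a simplicial
$(d-1)$-polytope with $n=2\eps+r\ell$ vertices. Put $s=n/2$. We number the
vertices $u_1,\ldots,u_n$ so that, for $1\leq k\leq s$, the points
$u_{2k-1}$ and $u_{2k}$ are the ends of one of the segments or of an edge
of one of the $\ell$-gons. We let $u_1,u_2$ be the ends of a segment. The
sets $\{2k-1,2k\}$ are called \emph{pairs}.

Let $L$ be the boundary complex of $K$, regarded as a family of subsets of
$[n]$ that includes the empty set. It is the join of $\eps$ two-point
complexes and $r$ cycles of length $\ell$. In each cycle, every second
edge is a pair.

Let $U\subset\RR^n$ be the $d$-dimensional space of all vectors
$(\psi(u_1),\ldots,\psi(u_n))$, where $\psi$ is an affine function. Let
$E=\RR^n/U$, and let $w_i\in E$ be the class of the $i$-th unit vector.
Thus $\sum\gamma_iw_i=0$ if and only if $\gamma\in U$. The coordinate
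along the first segment shows that $(1,-1,0,\ldots,0)\in U$, so
\begin{equation}\label{E4.2}
 w_1=w_2.
\end{equation}
By a \emph{positive relation} we mean a linear relation all of whose
coefficients are positive. The next lemma is Gale duality for $K$, in a
form that allows perturbations.

\begin{lemma}\label{L4.1}
Let $w_1',\ldots,w_n'\in E$ be sufficiently close to $w_1,\ldots,w_n$, and
let $S\subsetneq[n]$. Then the vectors $w_i'$ with $i\notin S$ satisfy a
positive relation if and only if $S\in L$.
\end{lemma}
\begin{proof}
Let $S\in L$. Some affine function vanishes at the vertices in $S$ and is
positive at all others. So the $w_i$ with $i\notin S$ satisfy a positive
relation. They also span $E$, because the vertices in $S$ are affinely
independent and an element of $U$ can take any prescribed values on $S$.
Hence the origin is an interior point of their convex hull. This remains
true after a small perturbation, and it yields a positive relation.

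Let $S\notin L$. Since $K$ is simplicial, no proper face contains all
vertices in $S$. So no nonzero affine function that is nonnegative on $K$
vanishes at these vertices. Hence the origin lies outside the convex hull
of the $w_i$ with $i\notin S$. This also remains true after a small
perturbation.
\end{proof}

We now project a product of $s$ polygons so that the faces at almost every
vertex are described by $L$.

\begin{lemma}\label{L4.2}
For every even $m\geq4$ there is a $d$-polytope $Q_{\ell,m}$ with the
following properties.
\begin{enumerate}[(i)]
\item Some facet of $Q_{\ell,m}$ has at most $3^{d-1}$ nonempty faces.
\item For fixed $\ell$ and every integer $q\geq1$,
\begin{equation}\label{E4.3}
 \lim_{m\to\infty}\frac{y(Q_{\ell,m};q)}{m^s}
 =(2q)^\eps\Big(1+\ell\Big(q^2-\frac38\Big)\Big)^r.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We first build a deformed product. For a small $\delta>0$, put
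\begin{equation*}
 v_0=(-1,0),\qquad v_j=\Big(1,\ \delta\,\frac{2j-m}{m}\Big)
 \quad(1\leq j\leq m-1).
\end{equation*}
The inequalities $v_j\cdot p\leq|v_j|$ define an $m$-gon circumscribed
about the unit circle, with edges in the cyclic order $0,1,\ldots,m-1$.
Write the points of $\RR^n$ as $(p_1,\ldots,p_s)$ with
$p_k=(\xi_k,\zeta_k)\in\RR^2$. For $1\leq k\leq s$ and $0\leq j\leq m-1$,
consider the linear forms and inequalities
\begin{equation}\label{E4.4}
\begin{aligned}
 \varphi_{k,j}&=v_j\cdot p_k\leq M_k|v_j|
   &&\text{if $k=1$ or $j$ is odd},\\
 \varphi_{k,j}&=\delta\,v_j\cdot p_k+\zeta_{k-1}\leq\delta M_k|v_j|
   &&\text{if $k\geq2$ and $j$ is even}.
\end{aligned}
\end{equation}
Take $M_1=1$ and choose $M_2,\ldots,M_s$ in turn. The first $k-1$ groups
of inequalities bound $\zeta_{k-1}$. If $M_k$ is large, then for every
solution of these groups the $k$-th group defines an $m$-gon with the same
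cyclic order of edges. Hence the possible sets of tight inequalities are
the same as for a product of $s$ polygons with $m$ edges each. The
polytope $\Pi\subset\RR^n$ defined by \eqref{E4.4} is therefore
combinatorially equivalent to this product.

Give $\varphi_{k,j}$ the \emph{colour} $2k$ if $j$ is odd and $2k-1$ if
$j$ is even. At each of the $m^s$ vertices of $\Pi$, exactly one
inequality of each colour is tight. The faces containing a vertex $o$ are
the faces $G(o,S)$ with $S\subseteq[n]$, where $G(o,S)$ is obtained by
keeping tight the colours outside $S$. If $S$ contains $e$ pairs, then
$G(o,S)$ is combinatorially a product of $e$ polygons and $|S|-2e$
segments. Its number of vertices is
\begin{equation}\label{E4.5}
 V(S)=2^{|S|-2e}m^e.
\end{equation}

Next we define the projection. Let $\rho$ be the linear map from the space
of linear forms on $\RR^n$ to $E$ given by
\begin{equation*}
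 \rho(\xi_k)=w_{2k}\quad(k\leq s),\qquad
 \rho(\zeta_k)=w_{2k+1}\quad(k<s),\qquad \rho(\zeta_s)=0.
\end{equation*}
It is surjective by \eqref{E4.2}, so its kernel has dimension $d$. A basis
of the kernel defines a surjective linear map $\RR^n\to\RR^d$. Let
$Q_{\ell,m}$ be the image of $\Pi$.

Call a face of $\Pi$ \emph{visible} if it is the set of maximum points of
a nonzero form in $\ker\rho$. Taking preimages identifies the poset of
nonempty proper faces of $Q_{\ell,m}$ with the poset of visible faces. The
forms whose set of maximum points is a given proper face $G$ are the
combinations, with positive coefficients, of the $\varphi_{k,j}$ that are
tight on $G$. Thus $G$ is visible if and only if the images of these
$\varphi_{k,j}$ under $\rho$ satisfy a positive relation.

If $(k,j)\neq(1,0)$ and $\varphi_{k,j}$ has colour $i$, then
$\rho(\varphi_{k,j})=w_i+O(\delta)$. This is read off from \eqref{E4.4},
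with the help of \eqref{E4.2} when $k=1$ and $j$ is even. Call a vertex of
$\Pi$ \emph{good} if the inequality for $\varphi_{1,0}$ is not tight at
it. We fix $\delta$ so small that Lemma~\ref{L4.1} applies. Then, for
every good vertex $o$,
\begin{equation}\label{E4.6}
 G(o,S)\text{ is visible}\quad\Longleftrightarrow\quad S\in L.
\end{equation}

To prove (i), choose one end of each segment and, in each $\ell$-gon, one
edge that is not a pair. Together they form a facet $S$ of $L$ that
contains no pair. For a good vertex $o$, the face $G(o,S)$ is a
combinatorial $(d-1)$-cube, and it is a maximal visible face by
\eqref{E4.6}. Its image is the required facet.

To prove (ii), we distribute each multichain of visible faces equally
among the vertices of its smallest member. This gives
\begin{equation*}
 y(Q_{\ell,m};q)=\sum_o\ \sum_{S_1\subseteq\cdots\subseteq S_q}
 \frac1{V(S_1)},
\end{equation*}
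where all the $G(o,S_i)$ are required to be visible. The inner sum is at
most $(q+1)^n$, and the proportion of vertices that are not good is $2/m$.
These vertices therefore do not affect the limit. By \eqref{E4.5}, neither
do the terms in which $S_1$ contains a pair. There are
$(q-1)^{|S\setminus S_1|}$ multichains with first member $S_1$ and last
member $S$, where $0^0=1$. So by \eqref{E4.6} the limit equals
\begin{equation*}
 \sum_{S\in L}\
 \sum_{\substack{S_1\subseteq S\\ S_1\text{ contains no pair}}}
 2^{-|S_1|}(q-1)^{|S\setminus S_1|}.
\end{equation*}
Put $\tau=q-\frac12$. The inner sum is a product, with a factor
$\tau^2-\frac14$ for each pair in $S$ and a factor $\tau$ for each other
element of $S$. The outer sum then factors over the parts of the join $L$.
A two-point complex contributes $1+2\tau=2q$, and a cycle contributes
\begin{equation*}
 1+\ell\tau+\frac\ell2\tau^2+\frac\ell2\Big(\tau^2-\frac14\Big)
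 =1+\ell\Big(q^2-\frac38\Big).
\end{equation*}
This proves \eqref{E4.3}.
\end{proof}

By \eqref{E2.1} and \eqref{E4.1}, the series $\sum_{q\geq1}\alpha(q)x^q$
equals the polynomial
\begin{equation}\label{E4.7}
 a(z)=\sum_{j=1}^da_jz^j=z(1+z)\,\bigl((8\LL^2-3)^rR_\eps\bigr)(t).
\end{equation}
We show that it is a limit of rescaled chain polynomials.

\begin{proposition}\label{P4.3}
\begin{enumerate}[(i)]
\item There are $d$-polytopes $Q_i$, each with a simplex facet, and
numbers $\lambda_i\to\infty$ such that $f(Q_i;z)/\lambda_i\to a(z)$
coefficientwise.
\item For all large $i$, we have $f(Q_i;z)\in\RZ$.
\item The $a_j$ are nonnegative, and
\begin{equation}\label{E4.8}
 \alpha(j)-(j-1)\alpha(j-1)\leq a_j\leq\alpha(j),\qquad j\geq2.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\lambda=2^\eps(\ell/8)^rm^s$. By \eqref{E4.3}, the quotient
$y(Q_{\ell,m};q)/\lambda$ tends to $q^\eps(8q^2-3+8/\ell)^r$ as
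$m\to\infty$. Now let $\ell\to\infty$, with $m=m(\ell)$ growing fast
enough. Then $\lambda\to\infty$, and the quotient tends to $\alpha(q)$ for
$q=1,\ldots,d$. By \eqref{E4.7},
\begin{equation}\label{E4.9}
 \alpha(q)=\sum_{j\geq1}a_j\binom{q-1}{j-1}.
\end{equation}
This is the same invertible triangular system as in \eqref{E2.2}. Hence
$f(Q_{\ell,m};z)/\lambda\to a(z)$. By Lemmas~\ref{L3.2}
and~\ref{L4.2}(i), we can replace $Q_{\ell,m}$ by a polytope with a
simplex facet without changing the limit. This proves (i).

With $\kappa=\sqrt{3/8}$, we have $8\LL^2-3=8(\LL+\kappa)(\LL-\kappa)$. By
\eqref{E4.7} and Lemma~\ref{L2.1}, $a(z)$ has degree $d$ and $d$ distinct
real zeros. Every real polynomial of degree $d$ that is close enough to
$a(z)$ has the same property, and (ii) follows.

The $a_j$ are nonnegative by (i). Finally, \eqref{E4.9} gives
\begin{equation*}
 0\leq\alpha(j)-a_j=\sum_{k<j}a_k\binom{j-1}{k-1}
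 \leq(j-1)\sum_{k<j}a_k\binom{j-2}{k-1}=(j-1)\alpha(j-1).\qedhere
\end{equation*}
\end{proof}

\section{Nonreal zeros and the failure of log-concavity}\label{S5}
\hspace*{\parindent}
We now glue the two families and compare their contributions. The first
lemma shows that they can be mixed in any proportion.

\begin{lemma}\label{L5.1}
Let $\mu,\nu>0$. There are integers $N_i\geq3$ such that the polytopes
$P_i=Q_i\#T_{N_i}$ satisfy
\begin{equation*}
 \frac{\mu}{\lambda_i}f(P_i;z)\longrightarrow\mu a(z)+\nu b(z)
 \qquad(i\to\infty).
\end{equation*}
\end{lemma}
\begin{proof}
Take $N_i=3+\lfloor3\nu\lambda_i/\mu\rfloor$. Then use \eqref{E3.1} with
Propositions~\ref{P3.3}(i) and~\ref{P4.3}(i).
\end{proof}

We choose the weights so that the two contributions to the coefficient of
$z^2$ are almost equal. Let
\begin{equation}\label{E5.1}
 g(z)=\sum_{j=1}^dg_jz^j=\frac{a(z)}{\alpha(2)}+\frac{b(z)}{\beta(3)}.
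\end{equation}

\begin{lemma}\label{L5.2}
If $r\geq18$, then
\begin{equation}\label{E5.2}
 g_2\leq2,\qquad
 g_1g_3\geq(1-10^{-6})\,\frac38\Big(\frac{92}{87}\Big)^r,\qquad
 \frac{g_4}{g_3^2}<\frac1{100}.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{E3.3} and \eqref{E4.8}. The values of
$8q^2-3$ at $q=2,3,4$ are $29$, $69$ and $125$. Put
\begin{equation*}
 X=\frac{\alpha(3)}{\alpha(2)}
  =\Big(\frac32\Big)^\eps\Big(\frac{69}{29}\Big)^r>2\cdot10^6.
\end{equation*}
By Propositions~\ref{P3.3}(ii) and~\ref{P4.3}(iii),
\begin{equation*}
 g_1\geq\frac{\beta(2)}{\beta(3)}=\frac38\Big(\frac23\Big)^{2r+\eps},
 \qquad g_3\geq X-2\geq(1-10^{-6})X.
\end{equation*}
Since $\frac49\cdot\frac{69}{29}=\frac{92}{87}$, the second bound follows.
The same propositions give
\begin{equation*}
 g_4\leq\frac{\alpha(4)}{\alpha(2)}+\frac{\beta(5)}{\beta(3)}
 =2^\eps\Big(\frac{125}{29}\Big)^r+3\Big(\frac53\Big)^{2r+\eps}.
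\end{equation*}
Therefore
\begin{align*}
 \frac{g_4}{X^2}
 &\leq\Big(\frac89\Big)^\eps\Big(\frac{3625}{4761}\Big)^r
   +3\Big(\frac{20}{27}\Big)^\eps\Big(\frac{21025}{42849}\Big)^r\\
 &<\frac89\,(0.77)^{18}+3\cdot2^{-18}<0.009.
\end{align*}
Together with the lower bound for $g_3$, this gives the third bound.
\end{proof}

These estimates suffice for both results on polytopes.

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Let $d\geq38$. Then $r\geq18$ in \eqref{E4.1}. Since
$(92/87)^{18}=2.734\ldots$, Lemma~\ref{L5.2} gives $g_1g_3>1.02$ and
\begin{equation*}
 \frac{g_2^2}{g_1g_3}+\frac{3g_2g_4}{g_3^2}<\frac{4}{1.02}+0.06<4.
\end{equation*}
By Lemma~\ref{L2.2}, $g(z)$ has a nonreal zero.

Apply Lemma~\ref{L5.1} with $\mu=1/\alpha(2)$ and $\nu=1/\beta(3)$.
Positive multiples of the polynomials $f(P_i;z)$ converge to $g(z)$. By
Hurwitz's theorem, $f(P_i;z)$ has a nonreal zero for all large $i$, and by
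\eqref{E1.1} so does $h(P_i;x)$. On the other hand, the chain polynomials
of the summands $T_{N_i}$ and $Q_i$ belong to $\RZ$ for all large $i$, by
Propositions~\ref{P3.3}(i) and~\ref{P4.3}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Let $d\geq88$, so that $r\geq43$. Since $(92/87)^{43}=11.05\ldots$,
Lemma~\ref{L5.2} gives $g_1g_3>4\geq g_2^2$. So for large $i$ the polytope
$P=P_i$ of the preceding proof satisfies $c_2(P)^2<c_1(P)c_3(P)$.

The coefficients of $h(P;x)$ are positive, because the barycentric
subdivision is the boundary complex of a simplicial polytope. Suppose that
they are log-concave. Convolution preserves log-concavity of nonnegative
sequences without internal zeros \cite{S1989}. Hence the series
\begin{equation*}
 \frac{h(P;x)}{(1-x)^d}=1+\sum_{q\geq1}y(P;q)x^q
\end{equation*}
has log-concave coefficients. But \eqref{E2.2} gives
\begin{equation*}
 y(P;2)^2-y(P;1)y(P;3)=c_2(P)^2-c_1(P)c_3(P)<0.
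\end{equation*}
This contradiction proves (i).

For (ii), fix $j\geq2$ and replace \eqref{E5.1} by
$g=a/\alpha(j)+b/\beta(j+1)$. By \eqref{E3.3} and \eqref{E4.8}, we have
$g_j\leq2$, and as $d\to\infty$ we have $a_{j+1}\sim\alpha(j+1)$ and
$b_{j-1}\sim\beta(j)$. Thus
\begin{align*}
 g_{j-1}g_{j+1}
 &\geq(1-o(1))\frac{\beta(j)}{\beta(j+1)}\cdot
      \frac{\alpha(j+1)}{\alpha(j)}\\
 &=(1-o(1))\,\frac{j^2-1}{j^2+2j}
   \left(\frac{8-3/(j+1)^2}{8-3/j^2}\right)^r.
\end{align*}
The base of the last power exceeds $1$. Hence $g_{j-1}g_{j+1}>g_j^2$ for
all large $d$, and Lemma~\ref{L5.1} supplies the required polytopes.
\end{proof}

\begin{remark}
We do not claim that the bounds $38$ and $88$ are optimal. In particular,
our argument does not decide whether $f(P;z)$ can have nonreal zeros when
$6\leq d\leq37$.
\end{remark}

\section{The real zeros of
\texorpdfstring{$A_n^\pm(x)$ and $B_n^\pm(x)$}{the signed Eulerian polynomials}}
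\label{S6}
\hspace*{\parindent}
The polynomials of Theorem~\ref{T1.3} are again sums of two terms. We
treat them with the comparison argument of \cite{TL2026}.

Call a real polynomial $p(t)$ of degree $e\geq1$ \emph{admissible} if its
leading coefficient is positive, $p(1)=1$, $p(-1)=(-1)^e$, and each of
$p-1$ and $p+1$ has $e$ distinct zeros in $[-1,1]$. Part (i) of the next
lemma is \cite[Lemma~3.6]{TL2026}. Part (ii) is derived from the
derivative inequality \cite[Lemma~3.4]{TL2026} in the proof of
\cite[Theorem~3.5]{TL2026}.

\begin{lemma}[{\cite{TL2026}}]\label{L6.1}
\begin{enumerate}[(i)]
\item $R_n(t)$ is admissible for $n\geq6$.
\item Let $p(t)$ be admissible of degree $e\geq3$, and put
$\sigma_i=(-1)^{e-i}$. Then there are points $-1<t_1<\cdots<t_e<1$ with
$p(t_i)=-\sigma_it_i$ and $\sigma_ip'(t_i)\geq e$.
\end{enumerate}
\end{lemma}

For type $A$ we need the following consequence of part (i).

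\begin{lemma}\label{L6.2}
If $n>m\geq2$, then $R_n+R_m$ and $R_n-R_m$ belong to $\RZ$.
\end{lemma}
\begin{proof}
Since $R_n\pm R_m=\LL^{m-2}(R_{n-m+2}\pm R_2)$, we may assume that $m=2$.
For $n\geq7$, the polynomial $R_n\pm R_2=\LL(R_{n-1}\pm1)$ belongs to
$\RZ$ by Lemma~\ref{L6.1}(i). The remaining cases are
\begin{align*}
 2(R_3\pm R_2)&=(3t\mp1)(t\pm1),\\
 R_4\pm R_2&=t(3t^2-2\pm1),\\
 2(R_5\pm R_2)&=(t\pm1)(15t^3\mp15t^2\pm2),\\
 2(R_6\pm R_2)&=t(45t^4-60t^2+17\pm2).
\end{align*}
The cubic $15t^3-15t^2+2$ takes the values $-28$, $2$, $-2/9$, $2$ at
$t=-1$, $0$, $2/3$, $1$, so its zeros are real. The zeros of the other
cubic are their negatives. Each of the two quartics is a quadratic in
$t^2$ with two positive zeros.
\end{proof}

For type $B$, define
\begin{equation}\label{E6.1}
 S_0=1,\qquad S_{n+1}=tS_n+(t^2-1)S_n'.
\end{equation}

\begin{lemma}\label{L6.3}
For $n\geq2$, the polynomials $S_n+1$ and $S_n-1$ belong to $\RZ$.
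\end{lemma}
\begin{proof}
The claim is clear for $S_2=2t^2-1$. We show by induction that $S_n$ is
admissible of degree $n$ for $n\geq3$. The polynomial $S_3=6t^3-5t$ is
odd, and $S_3-1=(t-1)(6t^2+6t+1)$. So $S_3$ is admissible.

Assume that $S_n$ is admissible. By \eqref{E6.1}, $S_{n+1}$ has degree
$n+1$, a positive leading coefficient, and the required values at $\pm1$.
At the points given by Lemma~\ref{L6.1}(ii) for $p=S_n$, we have
\begin{equation*}
 -\sigma_iS_{n+1}(t_i)=t_i^2+(1-t_i^2)\sigma_iS_n'(t_i)
 \geq1+(n-1)(1-t_i^2)>1.
\end{equation*}
Thus $S_{n+1}$ takes both values $1$ and $-1$ in each interval
$(t_i,t_{i+1})$. It also takes both in $(t_n,1]$, since $S_{n+1}(t_n)<-1$
and $S_{n+1}(1)=1$. The same holds in $[-1,t_1)$, since
$(-1)^nS_{n+1}(t_1)>1$ and $(-1)^nS_{n+1}(-1)=-1$. This gives $n+1$
distinct zeros of each of $S_{n+1}\pm1$ in $[-1,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
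Let $m=\lceil n/2\rceil$. The signed enumerations of D\'esarm\'enien and
Foata~\cite{DF1992} and of Reiner~\cite{R1995}, see also \cite{FKLP2021},
state that
\begin{equation*}
 A_n^+(x)-A_n^-(x)=(1-x)^{n-m}A_m(x),\qquad
 B_n^+(x)-B_n^-(x)=(1-x)^n.
\end{equation*}
The polynomial $B_n=B_n^++B_n^-$ satisfies
$\sum_{q\geq0}(2q+1)^nx^q=B_n(x)/(1-x)^{n+1}$, see \cite{B1994}. This
series is obtained by applying
$1+2x\frac{d}{dx}=1+(t^2-1)\frac{d}{dt}$ a total of $n$ times to
$1/(1-x)=(t+1)/2$. By \eqref{E6.1} and induction, it equals
$(t+1)S_n(t)/2$. Hence $B_n(x)=(1-x)^nS_n(t)$. Together with
\eqref{E2.1}, this gives
\begin{equation*}
 2A_n^\pm(x)=(1-x)^{n-1}\bigl(R_n(t)\pm R_m(t)\bigr),\qquad
 2B_n^\pm(x)=(1-x)^n\bigl(S_n(t)\pm1\bigr).
\end{equation*}
For real $\theta$, the product $(1-x)(t-\theta)=(1-\theta)+(1+\theta)x$ is
a real polynomial in $x$ of degree at most one. So Lemma~\ref{L6.3} shows
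that $B_n^\pm\in\RZ$ for $n\geq2$, and Lemma~\ref{L6.2} shows that
$A_n^\pm\in\RZ$ for $n\geq3$. Finally, $A_2^+=1$ and $A_2^-=x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al2026}
P. Alexandersson, Real-rooted Eulerian polynomials from permutations,
words, and paths, arXiv:2609.07325.

\bibitem{A2021}
C.A. Athanasiadis, Face numbers of barycentric subdivisions of cubical
complexes, Israel J. Math. 246 (2021) 423--439.

\bibitem{AK2023}
C.A. Athanasiadis, K. Kalampogia-Evangelinou, Chain enumeration, partition
lattices and polynomials with only real roots, Comb. Theory 3(1) (2023).

\bibitem{B1994}
F. Brenti, $q$-Eulerian polynomials arising from Coxeter groups, European
J. Combin. 15 (1994) 417--441.

\bibitem{BW2008}
F. Brenti, V. Welker, $f$-vectors of barycentric subdivisions, Math. Z.
259 (2008) 849--865.

\bibitem{DF1992}
J. D\'esarm\'enien, D. Foata, The signed Eulerian numbers, Discrete Math.
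99 (1992) 49--58.

\bibitem{FKLP2021}
J. Fulman, G.B. Kim, S. Lee, T.K. Petersen, On the joint distribution of
descents and signs of permutations, Electron. J. Combin. 28(3) (2021).

\bibitem{G2005}
\'S.R. Gal, Real root conjecture fails for five- and higher-dimensional
spheres, Discrete Comput. Geom. 34 (2005) 269--284.

\bibitem{JZ2000}
M. Joswig, G.M. Ziegler, Neighborly cubical polytopes, Discrete Comput.
Geom. 24 (2000) 325--344.

\bibitem{M2026}
S.-M. Ma, Sharp bounds and interlacing for linear combinations of
Eulerian-type polynomials, arXiv:2611.37621.

\bibitem{R1995}
V. Reiner, Descents and one-dimensional characters for classical Weyl
groups, Discrete Math. 140 (1995) 129--140.

\bibitem{RG1996}
J. Richter-Gebert, Realization Spaces of Polytopes, Lecture Notes in Math.
1643, Springer, Berlin, 1996.

\bibitem{SZ2010}
R. Sanyal, G.M. Ziegler, Construction and analysis of projected deformed
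products, Discrete Comput. Geom. 43 (2010) 412--435.

\bibitem{S1989}
R.P. Stanley, Log-concave and unimodal sequences in algebra,
combinatorics, and geometry, Ann. New York Acad. Sci. 576 (1989) 500--535.

\bibitem{TL2026}
H. Tang, L.L. Liu, Real zeros of $w$-polynomials: cycles and complete
cutsets, arXiv:2611.00912.

\bibitem{Z1995}
G.M. Ziegler, Lectures on Polytopes, Grad. Texts in Math. 152, Springer,
New York, 1995.

\bibitem{Z2004}
G.M. Ziegler, Projected products of polygons, Electron. Res. Announc.
Amer. Math. Soc. 10 (2004) 122--134.

\end{thebibliography}

\end{document}
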